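\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\XX}{\mathbb X}
\newcommand{\YY}{\mathbb Y}
\newcommand{\WW}{\mathbb W}
\newcommand{\bS}{\mathbb S}
\newcommand{\Pq}{\mathrm P}
\newcommand{\Eq}{\mathrm E}
\newcommand{\D}{\mathrm D}
\newcommand{\dd}{\mathrm d}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
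\newcommand{\vp}{\varphi}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Rough QFCLT for the RCM with ergodic conductances]{Quenched invariance principles in the rough path topology for random walks among degenerate ergodic conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the random walk among stationary ergodic conductances on $\Z^d$ together with its iterated integrals. The conductances may vanish and may have unbounded range. Given a unique infinite cluster and no explosion, we prove that the lifted walk converges in almost every environment to a Brownian rough path, in $p$-variation for $p>2$, if and only if $\sum_z\om(0,z)|z|^2$ is integrable on the cluster. The quenched statement was previously known under an additional hypothesis on the corrector, which fails for general ergodic laws. We deduce a quenched invariance principle for ergodic conductances on nilpotent groups. The proof rests on an anchored inequality for the variation of the lifted path.
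\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
Let $d\ge1$, let $E$ be the set of unordered pairs of distinct points of $\Z^d$, and let $\PP$ be a probability measure on $\Omega=[0,\infty)^E$. The number $\om(x,y)=\om(\{x,y\})$ is the \emph{conductance} between $x$ and $y$. We put $\om(x,x)=0$ and $\mu^\om(x)=\sum_y\om(x,y)$. The lattice acts on $\Omega$ by $(\tau_z\om)(x,y)=\om(z+x,z+y)$. Pairs of positive conductance are called \emph{open}, and $\cC_\infty(\om)$ is the union of the infinite open clusters.

\begin{assumption}\label{ass:law}
The measure $\PP$ has the following properties.
\begin{enumerate}[(i)]
\item It is invariant and ergodic under the shifts $\tau_z$.
\item Almost surely there is exactly one infinite open cluster.
\item Almost surely $\mu^\om(0)<\infty$.
\end{enumerate}
\end{assumption}

Let $\Omega_0=\{0\in\cC_\infty\}$ and $\PP_0=\PP[\,\cdot\mid\Omega_0]$, with expectation $\EE_0$. For $\om\in\Omega_0$ let $X$ be the Markov chain that starts at $0$ and jumps from $x$ to $y$ at rate $\om(x,y)$. This is the \emph{random conductance model} (RCM), and $\Pq_0^\om$ is its quenched law. The \emph{lift} of $X$ consists of the increments and the iterated integrals
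\[
 X_{s,t}=X_t-X_s,\qquad
 \XX_{s,t}=\sum_{s<u\le t}(X_{u-}-X_s)\otimes(X_u-X_{u-}).
\]
Vectors and tensors carry the Euclidean norm. The homogeneous $p$-variation of the lift is
\begin{equation}\label{eq:pvar}
 \|(X,\XX)\|_{p,T}=\sup_{0=t_0<\dots<t_k=T}
 \Big(\sum_{j=1}^k\big(|X_{t_{j-1},t_j}|\vee|\XX_{t_{j-1},t_j}|^{1/2}\big)^p\Big)^{1/p}.
\end{equation}

\begin{remark}
The antisymmetric part of $\XX$ is the signed area swept out by the walk. Neither this area nor the solution of a differential equation driven by $X$ is a continuous function of the path in the uniform topology. An ordinary invariance principle therefore does not determine their limits. Convergence of the lift in $p$-variation for some $p<3$ does \cite{Ly98,FV10}.
\end{remark}

\subsection{Main result}
Put $X^{(n)}_t=n^{-1}X_{n^2t}$ and $\XX^{(n)}_{s,t}=n^{-2}\XX_{n^2s,n^2t}$.

\begin{definition}\label{def:rough}
The \emph{rough quenched functional CLT} (rough QFCLT) holds with matrices $\Sigma^2$ and $A$ if, for $\PP_0$-a.e.\ $\om$ and every $T>0$, the following is true under $\Pq_0^\om$.
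\begin{enumerate}[(a)]
\item The process $(X_t^{(n)},\XX^{(n)}_{0,t})_{t\le T}$ converges in law in the Skorohod space to
\[
 \Big(B_t,\ \int_0^tB_s\otimes\circ\,\dd B_s-\frac t2A\Big)_{t\le T},
\]
where $B$ is a Brownian motion with covariance matrix $\Sigma^2$ and the integral is a Stratonovich integral.
\item For every $p>2$ the sequence $\|(X^{(n)},\XX^{(n)})\|_{p,T}$ is tight.
\end{enumerate}
\end{definition}

By interpolation, (a) and (b) give convergence in law in the $p$-variation Skorohod topology for all $p\in(2,3)$; see \cite[Section 2]{DOP21}. Let $\bar X$ be the continuous path obtained by interpolating $X$ linearly between its jump times.

\begin{assumption}[Integrability condition]\label{ass:mom}
$\EE_0\big[\sum_z\om(0,z)|z|^2\big]<\infty$.
\end{assumption}

\begin{theorem}[Rough quenched invariance principle]\label{thm:main}
Let Assumption~\ref{ass:law} hold.
\begin{enumerate}[(i)]
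\item Under Assumption~\ref{ass:mom} the walk does not explode, and the rough QFCLT holds with a deterministic matrix $\Sigma^2$ and with
\[
 A=\EE_0\Big[\sum_z\om(0,z)\,z\otimes z\Big].
\]
For $\PP_0$-a.e.\ $\om$ and $p\in(2,3)$, the path $n^{-1}\bar X_{n^2\cdot}$ with its iterated integral converges in law to the Stratonovich lift of $B$, in the $p$-variation topology of geometric rough paths. If moreover $\EE[1/\om(0,z)]<\infty$ for $|z|=1$, then $\Sigma^2$ is non-degenerate.
\item If Assumption~\ref{ass:mom} fails and the walk does not explode, then for $\PP_0$-a.e.\ $\om$ the sequence $(X_1^{(n)},\XX_{0,1}^{(n)})$ is not tight.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) Property (a) includes convergence of $X^{(n)}$ itself. This is obtained along the way and is not an input of the proof. The subject of the paper is the second level and the bound (b), neither of which follows from it.

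(ii) Since $\Sigma^2$ is the covariance in the ordinary CLT, it is also non-degenerate on the random graphs considered in \cite{DNS18}.

(iii) Let $f\in C_b^3$. By Lyons' continuity theorem, the solutions of $\dd Z=f(Z)\,\dd(n^{-1}\bar X_{n^2\cdot})$ converge in almost every environment to the solution of $\dd Z=f(Z)\circ\dd B$.
\end{remark}

On a nilpotent group, iterated integrals are among the coordinates of the walk. There the rough path topology is the natural tool even for an ordinary invariance principle. Let $\mathsf G$ be a lattice in a simply connected nilpotent Lie group with Lie algebra $\fg$, and let $\mathsf Z$ be a finite symmetric generating set of $\mathsf G$. We place conductances on the edges $\{x,xz\}$, $z\in\mathsf Z$, let $\mathsf G$ act by left translations, and start the walk at the neutral element $o$.

Let $\fg=\fg_1\supset\fg_2\supset\cdots$ be the lower central series. Choose complements $\fg_k=\fv_k\oplus\fg_{k+1}$, and let $\pr_k$ be the projections of $\fg=\bigoplus_k\fv_k$. The dilations are $\Delta_\varepsilon=\sum_k\varepsilon^k\pr_k$. The \emph{graded group} is the simply connected group whose bracket is $[u,v]_\infty=\pr_{j+k}[u,v]$ for $u\in\fv_j$ and $v\in\fv_k$.

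\begin{theorem}[Nilpotent groups]\label{thm:nil}
Suppose that Assumption~\ref{ass:law} holds on $\mathsf G$ and that $\EE_0[\mu^\om(o)]<\infty$. Then, for $\PP_0$-a.e.\ $\om$, the process $\Delta_{1/n}\log X_{n^2t}$ converges in law in the Skorohod space to $\log Z_t$. Here $Z$ solves $\dd Z=Z\circ\dd B$ on the graded group, and $B$ is a Brownian motion in $\fv_1$ with deterministic covariance. The covariance is non-degenerate if $\EE[1/\om(o,z)]<\infty$ for all $z\in\mathsf Z$.
\end{theorem}

The theory of the unlifted walk begins with the averaged invariance principles of Kipnis and Varadhan \cite{KV86} and of De Masi, Ferrari, Goldstein and Wick \cite{DFGW89}. Quenched versions were proved for percolation clusters and i.i.d.\ conductances in \cite{SS04,BB07,MP07,ABDH13}. Ergodic conductances were treated under moment conditions in \cite{ADS15,BS20}, on random graphs in \cite{DNS18}, and with long jumps in \cite{BCKW21}. A survey is \cite{Bi11}.

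For lifted walks, sums of i.i.d.\ steps were treated by Breuillard, Friz and Huesmann \cite{BFH09}, and periodic walks on nilpotent covering graphs by Ishiwata, Kawabi and Namba \cite{IKN20}. Deuschel, Orenshtein and Perkowski \cite{DOP21} extended the Kipnis--Varadhan theorem to the rough path topology. They derived the \emph{annealed} rough invariance principle for the RCM and identified the correction to the iterated integral. Their estimates use the stationarity of the environment process, which is lost once $\om$ is fixed.

The closest earlier work is that of B\"aumler, Berger, Orenshtein and Slowik \cite{BBOS26}. They extend the annealed theorem to degenerate and long-range conductances. They also prove a quenched theorem, provided the corrector derives from a stationary potential with more than two moments. Verifying this hypothesis calls for quantitative homogenization. It is not expected to hold for i.i.d.\ conductances in the plane, and it fails for general ergodic laws in every dimension (Example~\ref{ex:layer}). This left open whether the annealed theorem has a quenched counterpart in general.

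Theorem~\ref{thm:main} shows that it does, under the moment condition that is necessary for the lift to converge at all. No assumption is made on the corrector, on mixing, or on the geometry of the cluster. As far as we know, the rough QFCLT is new in each of the next three examples.

\begin{example}[Planar percolation]
For supercritical Bernoulli bond percolation on $\Z^2$, Theorem~\ref{thm:main} applies with $\Sigma^2=\sigma^2I$, where $\sigma>0$ by \cite{BB07,MP07}. In almost every configuration, the rescaled signed area of the walk converges to the L\'evy area of $B$.
\end{example}

\begin{example}[Layered conductances]\label{ex:layer}
Let $\mathsf u$ be the first unit vector and let $(c_k)_{k\in\Z}$ be i.i.d.\ uniform on $\{1,2\}$. Put $\om(x,x+\mathsf u)=c_{x_1}$, give the other nearest-neighbour edges conductance $1$, and close all remaining pairs. The first component of the corrector at $n\mathsf u$ equals $\sum_{0\le k<n}(1-c_k^{-1}/\EE[c_0^{-1}])$. This sequence is not tight, so no stationary potential exists. Theorem~\ref{thm:main} applies nevertheless.
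\end{example}

\begin{example}[Long-range percolation]
Open all nearest-neighbour edges, and open any other pair $\{x,y\}$ independently with probability $|x-y|^{-s}$. Give the open edges conductance $1$. The rough QFCLT holds, with non-degenerate $\Sigma^2$, if and only if $s>d+2$.
\end{example}

\begin{example}[Heisenberg group]
Theorem~\ref{thm:nil} covers all ergodic conductances on the discrete Heisenberg group for which $\om$ and $1/\om$ are integrable. The limit is a planar Brownian motion together with its L\'evy area, with no drift in the central direction.
\end{example}

\subsection{The method}
As usual, the walk is split into a martingale and a corrector $\chi$, which is an $L^2$-limit of gradients $\D\vp$ of bounded functions of the environment. If $\chi$ were itself such a gradient, Birkhoff's theorem would determine all the iterated integrals that involve it. The difficulty is to pass to the $L^2$-limit for a walk that starts at one given vertex.

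We take the strategy for this step from Deuschel, Nguyen and Slowik \cite{DNS18}. They bound the average size of a function that vanishes at the origin by an average of its gradient. The weight $(n/|x|)^{d-\varepsilon}$ in this \emph{anchored} inequality is singular at the origin. An ergodic theorem for such weights bounds the limit of the right-hand side by the $L^2$-norm of the gradient. Applying both to $\chi-\D\vp$ gives the $\ell^1$-sublinearity of the corrector.

We carry out these three steps with a different norm and a different weight. The norm is the $p$-variation $V_p(\Psi;N)$ of the lifted sum of an antisymmetric field $\Psi$ along the first $N$ steps of the walk. The weight is the expected number $g_N^\om(0,x)$ of visits to $x$ during these steps. For $\|\Psi\|=1$ our anchored inequality has the form
\begin{equation}\label{eq:anch-intro}
 \Pq_0^\om\big[V_p(\Psi;N)>\ell\sqrt N\big]
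 \le\frac{C_p}{\ell^2N}\sum_xg_N^\om(0,x)\,\fm(\tau_x\om)+\text{remainder},
\end{equation}
where $\fm-1$ is the energy density of $\Psi$. For simple random walk in $d\ge3$ and $N=n^2$, the weight $g_N/N$ is of order $n^{-d}(n/|x|)^{d-2}$ on $|x|\le n$, so it has the same shape as in \cite{DNS18}. The level sets and the co-area formula used there are replaced by a count of the oscillations of each height $\de$.

To count these oscillations we approximate $\Psi$ by the gradient of a function bounded by $\de$, which solves an obstacle problem. All errors are then controlled by the increments of the minimal energy as a function of $\de$. These increments are summable over dyadic $\de$, and this makes the remainder in \eqref{eq:anch-intro} vanish almost surely.

Several ingredients are classical. Counting oscillations with stopping times is the standard route to L\'epingle's inequality \cite{Le76,PX88}, and it was applied to iterated integrals in \cite{KZ19,DOP21}. A mass term regularizes the corrector in \cite{KV86}, and errors are summed over scales in \cite{DL01,CP12}. The splitting by an obstacle problem is akin to partial balayage in potential theory. Lemma~\ref{lem:stat} is the forward--backward argument of Lyons and Zheng \cite{LZ88}, and Lemma~\ref{lem:energy} is a Caccioppoli inequality.

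Section~\ref{sec:QIP} derives Theorems~\ref{thm:main} and \ref{thm:nil} from the anchored inequality. That inequality is proved in Section~\ref{sec:anch} for an arbitrary reversible chain. The ergodic theorems are collected in the appendix. The letter $\de$ always ranges over $2^\Z=\{2^k:k\in\Z\}$.

\section{Quenched invariance principle}\label{sec:QIP}
We treat both theorems together. Thus $\mathsf G$ is either $\Z^d$ or a nilpotent lattice, written multiplicatively with neutral element $o$. Except in the proof of Theorem~\ref{thm:main}(ii), we assume the hypotheses of Theorem~\ref{thm:main}(i) or of Theorem~\ref{thm:nil}. In both cases $\kappa=\EE_0[\mu^\om(o)]$ is positive and finite.

\subsection{The environment chain and the corrector}
A \emph{step} is a pair $e=(\om,z)$ with $\om\in\Omega_0$ and $\om(o,z)>0$. It leads from $e^-=\om$ to $e^+=\tau_z\om$, and its reversal is $\check e=(\tau_z\om,z^{-1})$. Let $Q(\om,\cdot)$ choose the step $(\om,z)$ with probability $\om(o,z)/\mu^\om(o)$, and put
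\[
 \pi(\dd\om)=\kappa^{-1}\mu^\om(o)\,\PP_0(\dd\om),\qquad
 \QQ(\dd e)=\int\pi(\dd\om)\,Q(\om,\dd e).
\]
The measures $\pi$ and $\PP_0$ are equivalent. The jumps of $X$ define a sequence of steps $e_1,e_2,\dots$ and a Markov chain $\xi_0=\om$, $\xi_n=e_n^+$. We write $\Pq_\om$ for their law and $P$ for the transition operator of $\xi$. The number of jumps of $X$ up to time $t$ is $K_t$.

\begin{lemma}\label{lem:env}
The measure $\QQ$ is invariant under reversal, and $P$ is ergodic with respect to $\pi$. For $\PP_0$-a.e.\ $\om$, the walk does not explode and $K_t/t\to\kappa$ almost surely.
\end{lemma}

\begin{proof}
We have $(\tau_z\om)(o,z^{-1})=\om(o,z)$, and the two ends of an open edge lie in the same cluster. The first claim thus follows from the shift invariance of $\PP$.

If $f\in L^2(\pi)$ and $Pf=f$, then $\EE_\QQ[(f(e^+)-f(e^-))^2]=0$. So almost surely $x\mapsto f(\tau_x\om)$ is constant on the connected set $\cC_\infty(\om)$. Its value there is a shift-invariant function of $\om$, and hence deterministic.

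The holding times are $\eta_i/\mu^{\xi_{i-1}}(o)$, with independent standard exponential variables $\eta_i$. When $\xi_0$ has law $\pi$ they form a stationary ergodic sequence with mean $1/\kappa$. Birkhoff's theorem gives the last claim.
\end{proof}

\begin{definition}\label{def:field}
A \emph{field} is a function $F\in L^2(\QQ)$ with values in a Euclidean space, and $\|F\|$ is its $L^2$-norm. It is \emph{odd} if $F(\check e)=-F(e)$. Its \emph{drift} is $QF(\om)=\int F(e)\,Q(\om,\dd e)$. For $m\le n$ we put
\[
 S_{m,n}(F)=\sum_{m<i\le n}F(e_i),\qquad
 \bS_{m,n}(F,F')=\sum_{m<i\le n}S_{m,i-1}(F)\otimes F'(e_i).
\]
Finally, $V_p(F;N)$ is the variation \eqref{eq:pvar} of $(S(F),\bS(F,F))$ over the partitions of $[0,N]$ by integers.
\end{definition}

For a function $\vp$ of the environment let $\vp^\pm(e)=\vp(e^\pm)$, $\D\vp=\vp^+-\vp^-$ and $\bar\vp=(\vp^++\vp^-)/2$. If $F$ is odd and $\vp$ is bounded, reversal gives
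\begin{equation}\label{eq:ibp}
 \EE_\QQ[\D\vp\otimes F]=-2\,\EE_\QQ[\vp^-\otimes F]=-2\,\EE_\pi[\vp\otimes QF].
\end{equation}
Summation by parts gives, for every field $F$,
\begin{align}
 \bS_{m,n}(\D\vp,F)&=S_{m,n}(\vp^-\otimes F)-\vp(\xi_m)\otimes S_{m,n}(F),\label{eq:sbp1}\\
 \bS_{m,n}(F,\D\vp)&=S_{m,n}(F)\otimes\vp(\xi_n)-S_{m,n}(F\otimes\vp^+).\label{eq:sbp2}
\end{align}

The \emph{position field} is $\Pi(\om,z)=z$ on $\Z^d$ and $\Pi(\om,z)=\log z$ on a nilpotent lattice. It is odd and square integrable. Let the \emph{corrector} $\chi$ be the componentwise orthogonal projection of $\Pi$ onto the closure of $\{\D\vp:\vp\text{ bounded}\}$, and let $\Phi=\Pi-\chi$. Both fields are odd. By \eqref{eq:ibp} we have $Q\Phi=0$, and $\EE_\QQ[\chi\otimes\Phi]=0$. We put
\begin{equation}\label{eq:Sigma}
 \Sigma^2=\kappa\,\EE_\QQ[\Phi\otimes\Phi].
\end{equation}
From now on $W$ is a Brownian motion with covariance $\Sigma^2/\kappa$.

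\begin{prop}[Martingale part]\label{prop:mart}
For $\pi$-a.e.\ $\om$, under $\Pq_\om$,
\[
 \Big(\frac1nS_{0,\lfloor n^2t\rfloor}(\Phi),\ \frac1{n^2}\bS_{0,\lfloor n^2t\rfloor}(\Phi,\Phi)\Big)_{t\ge0}
 \Longrightarrow\Big(W_t,\ \int_0^tW_s\otimes\dd W_s\Big)_{t\ge0},
\]
where the integral is an It\^o integral.
\end{prop}

\begin{proof}
For a.e.\ $\om$ the sums $S_{0,n}(\Phi)$ form a square integrable martingale. Apply Theorem~\ref{thm:erg}(i) to $Q(\Phi\otimes\Phi)$ and to $Q(|\Phi|^2\one_{|\Phi|>k})$, $k\in\mathbb N$. This gives the convergence of the predictable brackets and the Lindeberg condition. The first component therefore converges, by the martingale invariance principle \cite{He82}.

If martingales $M^n$ converge in law to $M$ and $\sup_n\Eq[|M^n_t|^2]<\infty$ for each $t$, then $(M^n,\int M^n_-\otimes\dd M^n)$ converges in law to $(M,\int M_-\otimes\dd M)$ \cite[Theorem 2.2]{KP91}. The moment bound holds here by Theorem~\ref{thm:erg}(ii).
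\end{proof}

\subsection{Sublinearity of the corrector on both levels}
The following estimate is the form in which we use the anchored inequality of Section~\ref{sec:anch}.

\begin{prop}[Quenched variation bound]\label{prop:var}
For every $p>2$ there is a constant $C_p$, depending only on $p$, with the following property. If $\Psi$ is an odd field, then for $\pi$-a.e.\ $\om$ and all $\ell>0$,
\[
 \limsup_{N\to\infty}\Pq_\om\big[V_p(\Psi;N)>\ell\sqrt N\big]\le C_p\,\frac{\|\Psi\|^2}{\ell^2}.
\]
\end{prop}

\begin{proof}
By homogeneity we may take $\|\Psi\|=1$. Let $\ell'\in2^\Z$. Apply Proposition~\ref{prop:anch} with $N=4^k$ and $\de_0=\ell'2^k$, and then Theorem~\ref{thm:erg}(iii) with $q=p-2$ and $f=5\fm$. Since $\EE_\pi[\fm]=2$, we get
\[
 \limsup_{k\to\infty}\Pq_\om\big[V_p(\Psi;4^k)>16\,\ell'2^k\big]\le\frac{10}{(1-2^{2-p})\,\ell'^2}
\]
for a.e.\ $\om$ and all $\ell'\in2^\Z$.

Given $\ell$, choose $\ell'\in(\ell/64,\ell/32]$. If $4^{k-1}<N\le4^k$, then $V_p(\Psi;N)\le V_p(\Psi;4^k)$ and $16\,\ell'2^k\le\ell\sqrt N$. The claim follows.
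\end{proof}

Let $F$ and $F'$ be non-zero odd fields. The field $(F/\|F\|,F'/\|F'\|)$ has squared norm $2$, and $\bS(F,F')/(\|F\|\|F'\|)$ is a block of its iterated sum. Hence, for a.e.\ $\om$ and all $\eta>0$,
\begin{equation}\label{eq:bilin}
 \limsup_{N\to\infty}\Pq_\om\Big[\max_{n\le N}|\bS_{0,n}(F,F')|>\eta N\Big]\le2C_3\,\frac{\|F\|\,\|F'\|}{\eta}.
\end{equation}

\begin{prop}[Sublinearity]\label{prop:sub}
For $\pi$-a.e.\ $\om$, the two quantities
\[
 \frac1{\sqrt N}\max_{n\le N}|S_{0,n}(\chi)|,\qquad
 \frac1N\max_{n\le N}\Big|\bS_{0,n}(\Pi,\Pi)-\bS_{0,n}(\Phi,\Phi)+\frac n2\,\EE_\QQ[\chi\otimes\chi]\Big|
\]
tend to $0$ in $\Pq_\om$-probability.
\end{prop}

\begin{proof}
Choose bounded $\vp_k$ such that $\chi_k=\chi-\D\vp_k$ tends to $0$ in $L^2(\QQ)$. We discard the exceptional sets of all $k$ at once. We have $|S_{0,n}(\chi)|\le2\|\vp_k\|_\infty+V_3(\chi_k;N)$ for $n\le N$. The first assertion follows from Proposition~\ref{prop:var}, on letting $N\to\infty$ and then $k\to\infty$.

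For the second, bilinearity gives
\[
 \bS(\Pi,\Pi)-\bS(\Phi,\Phi)=\bS(\D\vp_k,\Pi)+\bS(\Phi,\D\vp_k)+\bS(\chi_k,\Pi)+\bS(\Phi,\chi_k).
\]
Odd fields have mean zero. So \eqref{eq:ibp}--\eqref{eq:sbp2} and Theorem~\ref{thm:erg}(i) show that, almost surely,
\begin{align*}
 n^{-1}\bS_{0,n}(\D\vp_k,\Pi)&\longrightarrow\EE_\QQ[\vp_k^-\otimes\Pi]=-\tfrac12\EE_\QQ[\D\vp_k\otimes\Pi],\\
 n^{-1}\bS_{0,n}(\Phi,\D\vp_k)&\longrightarrow-\EE_\QQ[\Phi\otimes\vp_k^+]=\EE_\pi[Q\Phi\otimes\vp_k]=0 .
\end{align*}
Recall that $u_n/n\to c$ implies $N^{-1}\max_{n\le N}|u_n-nc|\to0$. As $k\to\infty$, the first limit tends to $-\frac12\EE_\QQ[\chi\otimes\Pi]=-\frac12\EE_\QQ[\chi\otimes\chi]$.

By \eqref{eq:bilin}, the probability that one of the two remaining terms exceeds $\eta N$ before time $N$ is asymptotically at most $4C_3\|\chi_k\|\|\Pi\|/\eta$. This tends to $0$ as $k\to\infty$.
\end{proof}

\subsection{Convergence of the lifted walk}
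Let $\bar Y$ be the linear interpolation of $n\mapsto S_{0,n}(\Pi)$, and let $\bar\YY$ be its iterated integral. Let $\WW_t=\int_0^tW\otimes\circ\,\dd W$.

\begin{prop}[Discrete time]\label{prop:disc}
For $\pi$-a.e.\ $\om$ the following holds under $\Pq_\om$, on every bounded time interval.
\begin{enumerate}[(i)]
\item The pair $(n^{-1}S_{0,\lfloor n^2t\rfloor}(\Pi),\,n^{-2}\bS_{0,\lfloor n^2t\rfloor}(\Pi,\Pi))$ converges in law to $(W_t,\WW_t-\frac t2\EE_\QQ[\Pi\otimes\Pi])$. For each $p>2$ the sequence $V_p(\Pi;N)/\sqrt N$ is tight.
\item The pair $(n^{-1}\bar Y_{n^2t},n^{-2}\bar\YY_{0,n^2t})$ converges in law to $(W,\WW)$ in the uniform topology, and its $p$-variation is tight for each $p>2$. Consequently it converges in law in $p$-variation for $p\in(2,3)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Combine Propositions~\ref{prop:mart} and \ref{prop:sub} with the identities
\[
 \int_0^tW\otimes\dd W=\WW_t-\tfrac t2\EE_\QQ[\Phi\otimes\Phi],\qquad
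 \EE_\QQ[\Pi\otimes\Pi]=\EE_\QQ[\Phi\otimes\Phi]+\EE_\QQ[\chi\otimes\chi].
\]
Tightness follows from Proposition~\ref{prop:var}. Countably many $p$ suffice, because $V_p$ decreases in $p$.

(ii) At integer times, $\bar\YY_{m,n}=\bS_{m,n}(\Pi,\Pi)+\frac12S_{m,n}(\Pi\otimes\Pi)$. By Theorem~\ref{thm:erg}(i), $N^{-1}S_{0,N}(\Pi\otimes\Pi)\to\EE_\QQ[\Pi\otimes\Pi]$ almost surely, and therefore $\max_{i\le N}|\Pi(e_i)|=o(\sqrt N)$. So (i) gives convergence in the uniform topology.

By Chen's relation, the size $|\bar Y_{s,t}|\vee|\bar\YY_{s,t}|^{1/2}$ is subadditive. Split each interval of a partition into an interval with integer endpoints and at most two pieces of single steps. The size of a straight piece is its length. Minkowski's inequality and $p>2$ then give
\[
 \|(\bar Y,\bar\YY)\|_{p,N}\le V_p(\Pi;N)+3\,S_{0,N}(|\Pi|^2)^{1/2},
\]
which proves tightness.

A set of continuous geometric rough paths that is compact in the uniform topology and bounded in $p'$-variation is relatively compact in $p$-variation for $p>p'$ \cite[Chapter 8]{FV10}. This gives the last claim.
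\end{proof}

\begin{lemma}\label{lem:nondeg}
Let $\mathsf Z$ be the set of unit vectors of $\Z^d$, or the generating set of the nilpotent lattice. Suppose that $\EE[1/\om(o,z)]<\infty$ for $z\in\mathsf Z$. Let $u$ be a non-zero linear form, which in the nilpotent case vanishes on $\fg_2$. Then $\|u(\Phi)\|>0$.
\end{lemma}

\begin{proof}
Here $\PP_0=\PP$. Write $u_z=u(\Pi(\om,z))$. These numbers do not all vanish on $\mathsf Z$. The field $F(\om,z)=\one_{z\in\mathsf Z}\,u_z/\om(o,z)$ is odd and square integrable, and $QF=0$ since $\sum_{z\in\mathsf Z}u_z=0$. By \eqref{eq:ibp} it is orthogonal to $u(\chi)$. Hence $\EE_\QQ[u(\Phi)F]=\kappa^{-1}\sum_{z\in\mathsf Z}u_z^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) We have $X_t=S_{0,K_t}(\Pi)$ and $\XX_{s,t}=\bS_{K_s,K_t}(\Pi,\Pi)$. Also $\bar X_t=\bar Y_{\bar K_t}$, where $\bar K$ is continuous and increasing with $|\bar K-K|\le1$.

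By Lemma~\ref{lem:env}, $n^{-2}K_{n^2t}\to\kappa t$ locally uniformly, almost surely. The limits in Proposition~\ref{prop:disc} are continuous, so both convergences survive this change of time, with $B_t=W_{\kappa t}$. Moreover $\kappa\,\EE_\QQ[\Pi\otimes\Pi]=A$.

The $p$-variation does not depend on the parametrization, and $K_{n^2T}+1\le2\kappa n^2T$ with probability tending to one. So the tightness statements carry over as well, and with them the convergence in $p$-variation. Non-degeneracy follows from Lemma~\ref{lem:nondeg} and \eqref{eq:Sigma}.

(ii) Without explosion, the transition probabilities of $X$ are symmetric and stochastic, and they are positive on $\cC_\infty$. As in Lemma~\ref{lem:env}, the chain $(\tau_{X_k}\om)_{k\in\mathbb N}$ is then stationary and ergodic under $\PP_0$.

The variables $\sum_{k-1<u\le k}|X_u-X_{u-}|^2$ thus form a stationary ergodic sequence under the annealed law. Their mean is $\EE_0[\sum_z\om(0,z)|z|^2]=\infty$. Hence, almost surely,
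\[
 |X_1^{(n)}|^2-2\operatorname{tr}\XX^{(n)}_{0,1}=n^{-2}\sum_{u\le n^2}|X_u-X_{u-}|^2\longrightarrow\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
After $m$ jumps the walk is at $\exp\Pi(e_1)\cdots\exp\Pi(e_m)$. Let $I^k_t(y)\in\fg^{\otimes k}$ be the $k$-fold iterated integral of a path $y$ in $\fg$ over $[0,t]$. The Chen--Strichartz formula \cite{St87} states that
\[
 \log\big(\exp\Pi(e_1)\cdots\exp\Pi(e_m)\big)=\sum_k\Lambda_k\big(I_m^k(\bar Y)\big).
\]
The sum is finite. The linear map $\Lambda_k$ sends $y_1\otimes\dots\otimes y_k$ to a combination, with universal coefficients, of $k$-fold brackets of the $y_i$. Let $\Lambda_k^\infty$ be the same map for the graded bracket. Since $\Lambda_k$ takes values in $\fg_k$,
\[
 n^k\Delta_{1/n}\Lambda_k\longrightarrow\pr_k\Lambda_k=\Lambda_k^\infty\circ\pr_1^{\otimes k}.
\]

Iterated integrals of every order are continuous functions of a geometric rough path in $p$-variation, for $p\in(2,3)$ \cite{Ly98}. By Proposition~\ref{prop:disc}(ii), the processes $n^{-k}I^k_{n^2t}(\bar Y)$ therefore converge jointly in law to the Stratonovich integrals $I_t^k(W)$.

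Put $m=K_{n^2t}$ and use Lemma~\ref{lem:env}. We obtain that $\Delta_{1/n}\log X_{n^2t}$ converges in law to $\sum_k\Lambda_k^\infty(I_t^k(B))$, where $B_t=\pr_1W_{\kappa t}$. By the stochastic version of the same formula \cite{BA89}, this sum is $\log Z_t$. Lemma~\ref{lem:nondeg} gives non-degeneracy.
\end{proof}

\section{Anchored inequalities for reversible chains}\label{sec:anch}

\subsection{Setup and preliminaries}
No lattice is needed in this section. We are given a probability space of states with measure $\pi$, and a measurable space of steps $e$ with endpoints $e^\pm$. The steps carry an involution $e\mapsto\check e$ that exchanges the endpoints. A probability kernel $Q(x,\cdot)$ chooses a step with $e^-=x$, and $\QQ=\int\pi(\dd x)\,Q(x,\cdot)$ is assumed invariant under the involution.

We keep the notation of Definition~\ref{def:field}, and \eqref{eq:ibp}--\eqref{eq:sbp2} remain valid. Under the stationary law $\Pq_\pi$, the vectors $(e_1,\dots,e_N)$ and $(\check e_N,\dots,\check e_1)$ have the same distribution. The truncated Green operator is
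\[
 G_Nf(x)=\sum_{n=0}^{N-1}P^nf(x).
\]
Pointwise statements are understood for $\pi$-a.e.\ $x$.

Let $J_N(F,\lambda)$ be the largest number of disjoint intervals $(m,n]\subset(0,N]$ with $|S_{m,n}(F)|>\lambda$.

\begin{lemma}[Stationary estimates]\label{lem:stat}
For every odd field $F$, every $N\ge1$ and every $\lambda>0$,
\[
 \Eq_\pi\big[|S_{0,N}(F)|^2\big]\le4N\|F\|^2,\qquad
 \Eq_\pi\big[J_N(F,\lambda)\big]\le40\,N\lambda^{-2}\|F\|^2 .
\]
\end{lemma}

\begin{proof}
Put $U(e)=F(e)-QF(e^-)$, so that $QU=0$ and $\|U\|\le\|F\|$. Since $F$ is odd, $2F(e)=U(e)-U(\check e)-QF(e^+)+QF(e^-)$. Hence
\begin{equation}\label{eq:LZ}
 2S_{m,n}(F)=S_{m,n}(U)-\sum_{m<i\le n}U(\check e_i)-QF(\xi_n)+QF(\xi_m).
\end{equation}
The first sum is a martingale increment, and so is the second after reversing time. This gives the first bound.

If $|S_{m,n}(F)|>\lambda$, then one of the four terms on the right of \eqref{eq:LZ} exceeds $\lambda/2$ in norm. Stop the martingale $S_{0,n}(U)$ each time it has moved by more than $\lambda/4$ since the previous stop. Every interval $(m,n]$ with $|S_{m,n}(U)|>\lambda/2$ contains a stop. By orthogonality, the expected number of stops up to time $N$ is at most $16N\lambda^{-2}\|F\|^2$. The same holds for the reversed martingale.

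Disjoint intervals have distinct left endpoints and distinct right endpoints. So each of the last two terms contributes at most $4N\lambda^{-2}\|F\|^2$, by Chebyshev's inequality.
\end{proof}

For the rest of the section we fix an odd field $\Psi$ with $\|\Psi\|=1$, and put
\[
 \fm=1+Q|\Psi|^2 .
\]

\subsection{Approximation by bounded potentials}

\begin{lemma}[Obstacle problem]\label{lem:obst}
For each $\de\in2^\Z$ there are vector-valued functions $w_\de$ and $r_\de\in L^1(\pi)$ such that $|w_\de|\le\de$ and
\begin{equation}\label{eq:EL}
 Q(\Psi-\D w_\de)=-\de^{-2}\fm\,w_\de-r_\de,\qquad r_\de\cdot w_\de=\de\,|r_\de| .
\end{equation}
Moreover, the numbers $a_\de=\de\,\EE_\pi|r_\de|+\de^{-2}\EE_\pi[\fm|w_\de|^2]$ satisfy
\begin{equation}\label{eq:sum}
 \sum_{\de\in2^\Z}a_\de\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the functional
\[
 H_\de(w)=\|\Psi-\D w\|^2+2\de^{-2}\,\EE_\pi[\fm|w|^2]
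\]
on the set $\{|w|\le\de\}$, which is convex and weakly compact in $L^2(\pi)$. The functional is convex and, by dominated convergence, continuous on this set. So it has a minimizer $w_\de$. The minimum $h(\de)$ lies in $[0,1]$, since $H_\de(0)=1$.

Define $r_\de$ by the first equation in \eqref{eq:EL}. By \eqref{eq:ibp}, the derivative of $H_\de$ at $w_\de$ in a bounded direction $v$ is $-4\,\EE_\pi[r_\de\cdot v]$. Thus $\EE_\pi[r_\de\cdot(u-w_\de)]\le0$ whenever $|u|\le\de$. Take $u=\de r_\de/|r_\de|$ where $r_\de\ne0$. Since $r_\de\cdot w_\de\le\de|r_\de|$ pointwise, equality must hold almost everywhere.

Now let $w'=w_{\de/2}$. Convexity and $|w'|\le\de/2$ give
\[
 H_\de(w')\ge h(\de)+4\,\EE_\pi[r_\de\cdot(w_\de-w')]\ge h(\de)+2\de\,\EE_\pi|r_\de| .
\]
On the other hand, $h(\de/2)=H_\de(w')+6\de^{-2}\EE_\pi[\fm|w'|^2]$. Therefore
\[
 h(\de/2)-h(\de)\ge2\de\,\EE_\pi|r_\de|+\tfrac32(\de/2)^{-2}\,\EE_\pi[\fm|w_{\de/2}|^2].
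\]
Summing over $\de$ proves \eqref{eq:sum}.
\end{proof}

The fields $\Psi\otimes\bar w_\de$ and $\Psi\cdot\bar w_\de$ are odd. We have $2|\bar w_\de|^2\le|w_\de^+|^2+|w_\de^-|^2$, and $|\Psi|$ is invariant under reversal. Hence
\begin{equation}\label{eq:prod}
 \|\Psi\cdot\bar w_\de\|^2\le\|\Psi\otimes\bar w_\de\|^2\le\EE_\pi[\fm|w_\de|^2]\le\de^2a_\de .
\end{equation}

The energy density of $\Psi-\D w_\de$ depends on the scale $\de$, so the ergodic theorem cannot be applied to it directly. The next lemma compares it with the fixed function $\fm$.

\begin{lemma}[Anchored energy inequality]\label{lem:energy}
Let $\gamma_\de=Q|\Psi-\D w_\de|^2$. Then
\[
 G_N\gamma_\de(x)\le G_N\fm(x)+2P^N|w_\de|^2(x)+\frac4N\,\Eq_x\big[S_{0,N}(\Psi\cdot\bar w_\de)^2\big].
\]
\end{lemma}

\begin{proof}
Drop the index $\de$ and put $\Theta=\Psi-\D w$. By \eqref{eq:EL}, $w\cdot Q\Theta\le0$. Since $\D w=2(\bar w-w^-)$, it follows that $Q(\Theta\cdot\D w)\ge2Q(\Theta\cdot\bar w)$. Hence
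\[
 \gamma=Q(\Theta\cdot\Psi)-Q(\Theta\cdot\D w)\le\tfrac12\gamma+\tfrac12Q|\Psi|^2-2Q(\Theta\cdot\bar w).
\]
Using $\Theta\cdot\bar w=\Psi\cdot\bar w-\frac12\D|w|^2$, we get
\[
 \gamma\le\fm-1-4Q(\Psi\cdot\bar w)+2(P-I)|w|^2 .
\]
Apply $G_N$ to this inequality. The last term telescopes and is at most $2P^N|w|^2$. The third term becomes $-4\,\Eq_x[S_{0,N}(\Psi\cdot\bar w)]$. Finally use $G_N1=N$ and $4|s|\le N+4s^2/N$.
\end{proof}

\subsection{Anchored variation inequality}
Write $Y_{m,n}=S_{m,n}(\Psi)$, $\YY_{m,n}=\bS_{m,n}(\Psi,\Psi)$ and $\rho(m,n)=|Y_{m,n}|\vee|\YY_{m,n}|^{1/2}$. For $\de\in2^\Z$ define stopping times by
\[
 \sigma_0=0,\qquad\sigma_j=\inf\{n>\sigma_{j-1}:\rho(\sigma_{j-1},n)>4\de\}.
\]
Let $\cN_{N,\de}$ be the number of $j\ge1$ with $\sigma_j\le N$. It counts the oscillations of the lifted path at height $\de$.

\begin{lemma}[Anchored oscillation inequality]\label{lem:osc}
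For all $N\ge1$ and $\de\in2^\Z$ there is a function $R_{N,\de}\ge0$ such that
\[
 \de^2\,\Eq_x[\cN_{N,\de}]\le5\,G_N\fm(x)+R_{N,\de}(x),\qquad
 \EE_\pi[R_{N,\de}]\le45\,(N+\de^2)\,a_\de .
\]
\end{lemma}

\begin{proof}
Drop the index $\de$ from $w$, $r$ and $\gamma$. Let $b=Q(\Psi-\D w)$, and let $U$ be defined by
\[
 \Psi=U+b^-+\D w .
\]
Then $QU=0$ and $Q|U|^2\le\gamma$. By \eqref{eq:EL}, $\de|b|\le\fm+\de|r|$.

\emph{Step 1: the cost of one oscillation.} Suppose that $s=\sigma_{j-1}$ and $t=\sigma_j\le N$. On the first level,
\begin{equation}\label{eq:lev1}
 |Y_{s,t}|\le|S_{s,t}(U)|+S_{s,t}(|b^-|)+2\de .
\end{equation}
On the second level, \eqref{eq:sbp2} and $w^+=\bar w+\frac12\D w$ give
\[
 \YY_{s,t}=\bS_{s,t}(\Psi,U)+\bS_{s,t}(\Psi,b^-)+Y_{s,t}\otimes w(\xi_t)-S_{s,t}(\Psi\otimes\bar w)-\tfrac12S_{s,t}(\Psi\otimes\D w).
\]
By the definition of $t$, we have $|Y_{s,i-1}|\le4\de$ for $s<i\le t$. If also $|Y_{s,t}|\le4\de$, it follows that
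\begin{equation}\label{eq:lev2}
\begin{split}
 |\YY_{s,t}|\le{}&|\bS_{s,t}(\Psi,U)|+4\de\,S_{s,t}(|b^-|)+4\de^2\\
 &+|S_{s,t}(\Psi\otimes\bar w)|+\tfrac12S_{s,t}(|\Psi||\D w|).
\end{split}
\end{equation}
We claim that
\begin{equation}\label{eq:cost}
\begin{split}
 \de^2\le{}&|S_{s,t}(U)|^2+(4\de)^{-2}|\bS_{s,t}(\Psi,U)|^2+\de\,S_{s,t}(|b^-|)\\
 &+S_{s,t}(|\Psi||\D w|)+\de^2\,\one\{|S_{s,t}(\Psi\otimes\bar w)|>\de^2\}.
\end{split}
\end{equation}
Otherwise each of the five terms on the right is less than $\de^2$. Then \eqref{eq:lev1} gives $|Y_{s,t}|\le4\de$, and \eqref{eq:lev2} gives $|\YY_{s,t}|\le16\de^2$. This contradicts $\rho(s,t)>4\de$.

\emph{Step 2: summation.} Sum \eqref{eq:cost} over $j$ and take the expectation $\Eq_x$. On the right we may use all the intervals $(\sigma_{j-1}\wedge N,\sigma_j\wedge N]$, which partition $(0,N]$.

The first term is the squared increment of a martingale between stopping times. So is the second, because the integrand $(4\de)^{-1}Y_{\sigma_{j-1},i-1}$, for $\sigma_{j-1}<i\le\sigma_j$, is predictable and bounded by $1$. By orthogonality, each of these two terms contributes at most $G_N\gamma$.

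The third term contributes at most $G_N\fm+\de\,G_N|r|$. Since $|\Psi||\D w|\le\frac32|\Psi|^2+\frac12|\Psi-\D w|^2$, the fourth contributes at most $\frac32G_N\fm+\frac12G_N\gamma$. The indicators add up to at most $J_N(\Psi\otimes\bar w,\de^2)$. Altogether,
\[
 \de^2\,\Eq_x[\cN_{N,\de}]\le\tfrac52G_N\gamma+\tfrac52G_N\fm+\de\,G_N|r|+\de^2\,\Eq_x\big[J_N(\Psi\otimes\bar w,\de^2)\big].
\]

\emph{Step 3: the remainder.} By Lemma~\ref{lem:energy}, the asserted inequality holds with
\[
 R_{N,\de}(x)=5P^N|w|^2(x)+\frac{10}N\Eq_x\big[S_{0,N}(\Psi\cdot\bar w)^2\big]+\de\,G_N|r|(x)+\de^2\,\Eq_x\big[J_N(\Psi\otimes\bar w,\de^2)\big].
\]
Integrate with respect to $\pi$, and use Lemma~\ref{lem:stat} and \eqref{eq:prod}. The four terms are bounded by $5\de^2a_\de$, $40\de^2a_\de$, $Na_\de$ and $40Na_\de$, respectively.
\end{proof}

\begin{prop}[Anchored variation inequality]\label{prop:anch}
For $p>2$, $N\ge1$ and $\de_0\in2^\Z$,
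\[
 \Pq_x\big[V_p(\Psi;N)>16\de_0\big]\le\frac1{\de_0^2}\sum_{\de\le\de_0}\Big(\frac\de{\de_0}\Big)^{p-2}\big(5\,G_N\fm(x)+R_{N,\de}(x)\big).
\]
\end{prop}

\begin{proof}
Fix $\de$ and suppose that $\sigma_j\le m\le n<\sigma_{j+1}$. Then $|Y_{m,n}|\le8\de$. Chen's relation
\[
 \YY_{m,n}=\YY_{\sigma_j,n}-\YY_{\sigma_j,m}-Y_{\sigma_j,m}\otimes Y_{m,n}
\]
gives $|\YY_{m,n}|\le64\de^2$. Hence every interval $(m,n]$ with $\rho(m,n)>8\de$ contains one of the stopping times. A partition of $[0,N]$ has at most $\cN_{N,\de}$ such intervals.

On the event $\{\cN_{N,\de_0}=0\}$, every interval has $\rho\le8\de_0$. Sorting the intervals of a partition according to $8\de<\rho\le16\de$, we find on this event that
\[
 V_p(\Psi;N)^p\le\sum_{\de<\de_0}(16\de)^p\,\cN_{N,\de}.
\]
Thus $V_p(\Psi;N)>16\de_0$ always implies $\sum_{\de\le\de_0}(\de/\de_0)^p\cN_{N,\de}\ge1$. Markov's inequality and Lemma~\ref{lem:osc} complete the proof.
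\end{proof}

\appendix
\section{Ergodic theorem}
We work in the setting of Section~\ref{sec:anch} and assume that $P$ is ergodic with respect to $\pi$. Parts (i) and (ii) below are classical. Part (iii) takes the place of the weighted ergodic theorem in \cite{DNS18}.

\begin{theorem}\label{thm:erg}
Let $F\in L^1(\QQ)$ and $f\in L^1(\pi)$.
\begin{enumerate}[(i)]
\item For $\pi$-a.e.\ $x$, $n^{-1}S_{0,n}(F)\to\EE_\QQ[F]$ holds $\Pq_x$-almost surely.
\item For $\pi$-a.e.\ $x$, $N^{-1}G_Nf(x)\to\EE_\pi[f]$.
\item Let $q>0$ and let $(a_\de)_{\de\in2^\Z}$ be non-negative and summable. Suppose that $R_{N,\de}\ge0$ and $\EE_\pi[R_{N,\de}]\le C(N+\de^2)a_\de$. Then, for $\pi$-a.e.\ $x$ and all $\ell\in2^\Z$,
\[
 \lim_{k\to\infty}4^{-k}\sum_{\de\le\ell2^k}\Big(\frac\de{\ell2^k}\Big)^q\big(G_{4^k}f(x)+R_{4^k,\de}(x)\big)=\frac{\EE_\pi[f]}{1-2^{-q}} .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
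Under $\Pq_\pi$ the steps form a stationary Markov chain. A bounded harmonic function $h$ of this chain satisfies $h(e)=Qh(e^+)$. Then $Qh$ is $P$-invariant, so $h$ is constant and the chain is ergodic. Birkhoff's theorem and Fubini's theorem give (i). Part (ii) is Hopf's ergodic theorem for Markov operators \cite{Kr85}.

In (iii), the terms containing $f$ converge to the stated limit by (ii). For the other terms write $\de=\ell2^{k-j}$ with $j\ge0$. Then
\[
 \EE_\pi\Big[\sum_{k\ge0}4^{-k}\sum_{j\ge0}2^{-qj}R_{4^k,\ell2^{k-j}}\Big]
 \le C(1+\ell^2)\sum_{j\ge0}2^{-qj}\sum_\de a_\de<\infty .
\]
So the series in $k$ converges almost everywhere, and its terms tend to zero.
\end{proof}

\end{document}
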